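\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ph}{\varphi}
\newcommand{\Om}{\Omega}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
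\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[High entropy equilibrium states]{Uniqueness of high entropy equilibrium states on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a diagonalizable element $a$ acting on a finite volume quotient of a semisimple Lie group, we show that a bounded H\"older potential with a pressure gap at infinity has an equilibrium state. If all its equilibrium states have entropy above an explicit threshold, then there is only one, it mixes exponentially, and the pressure is analytic. The potential may vary freely along the centralizer of $a$. For the flow with two eigenvalues of equal multiplicity on the space of lattices, the threshold is the entropy in the cusp, and we obtain the optimal bound on the oscillation of the potential.
\end{abstract}
\maketitle

\section{Introduction}
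Fix positive integers $m,n$, and let $X_{m+n}=\SL_{m+n}(\bR)/\SL_{m+n}(\bZ)$ be the space of unimodular lattices in $\bR^{m+n}$. Let $a=a_1$, where
\[
a_t=\begin{pmatrix} e^{t/m}I_m & \\ & e^{-t/n}I_n\end{pmatrix}.
\]
The Haar measure has entropy $m+n$ under $a$. The largest entropy that can escape to infinity is also known.

\begin{thm}[\cite{KKLM17,Kad12,Kim24}]\label{Thm_cusp}
If $a$-invariant probability measures $\mu_k$ on $X_{m+n}$ tend to the zero measure, then $\limsup_k h_{\mu_k}(a)\leq m+n-1$. For some such sequence, $h_{\mu_k}(a)\to m+n-1$.
\end{thm}

In negative curvature, a main use of this number is in thermodynamic formalism. The \textit{pressure} of a bounded continuous real function $\ph$, called a potential, is
\[
P(\ph)=\sup_\mu\Big(h_\mu(a)+\int\ph\,d\mu\Big),
\]
where $\mu$ runs over the $a$-invariant probability measures. A measure attaining the supremum is an \textit{equilibrium state}. For transitive Anosov systems, each H\"older potential has exactly one \cite{Bow75}. The same holds for geodesic flows of non-compact pinched negatively curved manifolds if the pressure exceeds the pressure at infinity; see \cite{Vel17,GST23}, and \cite{CTW26} for other expansive systems.

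In higher rank the flow is not expansive. If $w$ commutes with $a$, the orbits of $x$ and $wx$ stay close forever, while the Birkhoff sums of $\ph$ along them may separate linearly. Such systems were studied in \cite{SV18,CPZ20,CRH24}, on compact spaces and for potentials which are constant, or have the Bowen property, in the neutral directions. For the zero potential on homogeneous spaces, see \cite{EL10} for uniqueness and \cite{KM26} for an effective version.

In this article we allow both cusps and arbitrary H\"older dependence on the neutral directions. Let $G$ be a connected semisimple Lie group with finite center, $\Gamma$ a lattice, and $X=G/\Gamma$. Let $a=\exp\xi_0$, where $\ad\xi_0$ is diagonalizable over $\bR$ and nonzero on every simple ideal of $\fg$. Write $\fg=\fv\oplus\fm\oplus\fu$ according to whether the eigenvalues of $\ad\xi_0$ are negative, zero, or positive. Let $h$ be the trace and $\chi$ the least eigenvalue of $\ad\xi_0|_\fu$, so that the Haar probability measure $m_X$ has entropy $h$. Put
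\[
r=\min_{0\neq\xi\in\fm}\rank(\ad\xi|_\fu)\quad\text{and}\quad\Theta=\frac{r\chi}{2}.
\]
Here $r\geq1$, because $\fu$ and $\fv$ are dual under the Killing form and generate $\fg$. A \textit{height function of exponent} $\kappa\in(0,\infty]$ is a proper function $\al:X\to[1,\infty)$, with $\log\al$ Lipschitz, such that for each $\theta<\kappa$
\begin{equation}\label{Eq_height}
\int_{U_1}\al(a^kux)\,du\leq C_\theta e^{-\theta k}\al(x)+C_\theta\qquad(k\geq0,\ x\in X).
\end{equation}
The set $U_1$ is the exponential of the unit ball of $\fu$. Height functions exist for every irreducible $\Gamma$ (Lemma \ref{Lem_height}). Write $\ph_\infty=\limsup_{x\to\infty}\ph(x)$. If $X$ is compact, we take $\al=1$, $\kappa=\infty$ and $\ph_\infty=-\infty$.

\begin{thm}\label{Thm_main}
Suppose that $X$ has a height function of exponent $\kappa$. Every bounded H\"older potential $\ph$ with $P(\ph)>\ph_\infty+h-\kappa$ has an equilibrium state. If moreover all equilibrium states of $\ph$ have entropy greater than $h-\Theta$, then:
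\begin{enumerate}
\item the equilibrium state is unique;
\item it has full support and is exponentially mixing for bounded H\"older functions;
\item for each bounded H\"older potential $\psi$, the function $s\mapsto P(\ph+s\psi)$ is real analytic near $0$.
\end{enumerate}
\end{thm}

Both hypotheses hold if $\sup\ph-\inf\ph<\min(\kappa,\Theta)$, whatever the H\"older exponent and norm of $\ph$. On $X_{m+n}$ the constants are explicit.

\begin{cor}\label{Cor_main}
Let $X=X_{m+n}$ and $a=a_1$.
\begin{enumerate}
\item Theorem \ref{Thm_main} holds with $h=m+n$, $\kappa=1$ and $\Theta=\frac{m+n}{2\max(m,n)}$. In particular, all its conclusions hold for every H\"older potential with $\sup\ph-\inf\ph<\Theta$.
\item For every $\eps>0$, some Lipschitz potential with $\sup\ph-\inf\ph\leq1+\eps$ has no equilibrium state. It satisfies $P(\ph)=\ph_\infty+m+n-1$.
\end{enumerate}
\end{cor}

\begin{rem}
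Thus the pressure condition is sharp for all $m,n$, and the oscillation bound is sharp when $m=n$. We do not know whether $\Theta$ can be replaced by $1$ when $m\neq n$, and we make no claim about uniqueness at low entropy.

Under the oscillation bound, the flow $(a_t)$ also has a unique equilibrium state. Indeed, the class of $\int_0^1\ph\circ a_t\,dt$ modulo coboundaries is preserved by the flow, hence so is its unique equilibrium state for $a$.
\end{rem}

The main step is to show that a transfer operator improves regularity along the centralizer. The use of non-integrability for this purpose goes back to Dolgopyat \cite{Dol98}. For contact Anosov flows, Tsujii \cite{Tsu10} obtained an $L^2$ gain of half the unstable Jacobian, and $\Theta$ plays that role here. We combine an $L^2$ estimate with bounds on the masses of small boxes, as in the volume bound for the fractal uncertainty principle \cite{DZ16}. The cusp is controlled by the Margulis functions of \cite{EMM98,KKLM17,GS20}.

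\textit{Structure of the paper.}
Section \ref{Sec2} expresses the pressure through a transfer operator and gives existence. Section \ref{Sec3} contains the regularity estimate. From it, Section \ref{Sec4} derives convergence of the operator and analyticity, and builds a mixing measure. The main results are deduced in Section \ref{Sec5}.

\section{Pressure estimates using height functions}\label{Sec2}
Choose an inner product on $\fg$ making the eigenspaces of $\ad\xi_0$ orthogonal. It defines a right invariant metric on $G$ and a metric $d$ on $X$. Let $V,M,U$ be the connected subgroups with Lie algebras $\fv,\fm,\fu$. They are unimodular, and multiplication maps $V\times M\times U$ diffeomorphically onto an open subset of $G$. Let $G_t,V_t,M_t,U_t$ be the exponentials of the closed balls of radius $t$. For $k\geq0$,
\[
a^{-k}U_ta^k\subset U_{te^{-\chi k}}\quad\text{and}\quad a^kV_ta^{-k}\subset V_{te^{-\chi k}}.
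\]
We write $\bE$ for an average with respect to Haar measure, and $C,c$ for positive constants which may change from line to line. Fix $x_*\in X$, let $\Om_R$ be the closed ball of radius $R$ about $x_*$, and put $\zeta_R=\min(1,d(\cdot,\Om_R))$. On $\Om_R$, the injectivity radius is at least $ce^{-CR}$ and the height function satisfies $\al\leq Ce^{CR}$. Functions and operators are measured by the norm
\[
\|f\|=\sup_X|f|/\al.
\]

Fix a smooth probability density $\omega$ on $U$, supported on $U_1$ and positive in its interior. For a bounded H\"older function $\ph$, put $S_k\ph=\sum_{i=0}^{k-1}\ph\circ a^i$ and
\begin{align*}
\Delta(x,u)&=\sum_{i\geq1}\big(\ph(a^{-i}ux)-\ph(a^{-i}x)\big),\\
L_\ph f(x)&=\int_U\omega(u)e^{\ph(ux)+\Delta(x,u)}f(aux)\,du.
\end{align*}
For bounded $u$, the $i$th term of $\Delta$ has size $O(e^{-ci})$ and H\"older constant $O(e^{Ci})$. Hence $\Delta$ is bounded and H\"older with a smaller exponent. These bounds depend only on the H\"older exponent and seminorm of $\ph$.

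The power $L_\ph^k$ is an integral over the \textit{paths} $x_0=x$, $x_i=au_ix_{i-1}$. We have $x_k=a^ku^{(k)}x$, where
\[
u^{(k)}=(a^{-(k-1)}u_ka^{k-1})\cdots(a^{-1}u_2a)u_1 .
\]
The weights telescope, so
\begin{equation}\label{Eq_power}
L_\ph^kf(x)=\int_U J_k(x,u)e^{S_k\ph(ux)}f(a^kux)\,du,\qquad J_k=\omega_ke^{\Delta},
\end{equation}
where $\omega_k$ is the density of $u^{(k)}$ when the $u_i$ are independent with density $\omega$. All the elements $u^{(k)}$ lie in one compact set $B_0\subset U$, and $a^iu^{(k)}x\in B_0x_i$ for $i\leq k$.

Each $\omega_k$ is an average of left translates of $\omega$. So it is positive in the interior of $U_1$, and Lipschitz uniformly in $k$. In particular, $\omega_k\geq c$ on some ball of radius $c$. Covering a bounded set $B\subset U$ by right translates of this ball, we get for $F\geq0$
\begin{equation}\label{Eq_compare}
\int_BF(ux)\,du\leq C_B\sup_{d(x',x)\leq C_B}\int_UJ_k(x',u)F(ux')\,du.
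\end{equation}
With $W_k=e^{S_k\ph}\cdot\al\circ a^k$, this and \eqref{Eq_power} give
\begin{equation}\label{Eq_W}
\int_BW_k(ux)\,du\leq C_B\|L_\ph^k\|\al(x),\qquad L_\ph^k\al(x)\leq C\int_{B_0}W_k(ux)\,du.
\end{equation}
Define
\[
q(\ph)=\lim_{k\to\infty}\frac1k\log\|L_\ph^k\|=\inf_{k\geq1}\frac1k\log\|L_\ph^k\al\|.
\]
By \eqref{Eq_W}, $q$ is monotone and convex, and $q(\ph+b)=q(\ph)+b$ for $b\in\bR$. So it is $1$-Lipschitz for the supremum norm.

\begin{lem}\label{Lem_height}
If $\Gamma$ is irreducible, there is a height function of some exponent $\kappa>0$. For $X_{m+n}$ and $a=a_1$, there is one of exponent $1$.
\end{lem}
\begin{proof}
Let $\al\geq1$ be proper with $\log\al$ Lipschitz. Suppose that for one integer $T\geq1$, some function $\al'$ with $c\al\leq\al'\leq C\al$ satisfies
\[
\int\omega(u)\al'(a^Tux)\,du\leq e^{-\theta T}\al'(x)+b,
\]
where $\theta>0$. Iterate this and use \eqref{Eq_compare} for $a^T$ and $\ph=0$. We obtain \eqref{Eq_height} with this $\theta$ for multiples $k$ of $T$, hence for all $k$.

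For irreducible non-uniform $\Gamma$, \cite[Lemma 4.3]{GS20} gives the displayed inequality for some $\theta>0$ and large $T$. The function $\al'$ there is proper and changes by a bounded factor under $G_1$. Take for $\al$ a smoothing of $1+\al'$.

On $X_{m+n}$, let $\al_i(x)$ be the largest reciprocal covolume of a rank $i$ subgroup of $x$. Put $\beta_i=m/i$ for $1\leq i\leq m$, and $\beta_i=n/(m+n-i)$ for $m<i<m+n$. By \cite[Sections 3 and 4]{KKLM17}, for each large $T$ some positive linear combination $\al'$ of $1$ and the $\al_i^{\beta_i}$ satisfies the displayed inequality, with a Gaussian density in place of $\omega$ and $CTe^{-T}$ in place of $e^{-\theta T}$. Here $C$ is independent of $T$. Thus $\al=1+\sum_i\al_i^{\beta_i}$ has exponent $1$.
\end{proof}

\begin{lem}\label{Lem_upper}
For every bounded H\"older potential $\ph$ and every $b\geq0$,
\[
P(\ph)\leq h+q(\ph)\quad\text{and}\quad\limsup_{R\to\infty}q(\ph+b\zeta_R)\leq\max\{q(\ph),\ph_\infty+b-\kappa\}.
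\]
\end{lem}
\begin{proof}
For the first inequality it suffices to consider an ergodic measure $\mu$. We use Katok's inequality \cite{Kat80}, which does not need compactness \cite[Section 2]{Riq18}. It says that if $\mu(E)>0$ and $E$ is covered by $N(k,\eps)$ Bowen balls of length $k$ and radius $\eps$, then $h_\mu(a)\leq\liminf_{\eps\to0}\liminf_k\frac1k\log N(k,\eps)$.

Take $E$ compact, with $S_k\ph/k\to\int\ph\,d\mu$ uniformly on $E$, and cover it by finitely many sets $V_\eps M_\eps U_\eps x$. Put $Q=a^{-k}U_\eps a^k$, and choose a maximal family of $u_l\in U_\eps$ with the $Qu_l$ disjoint. The sets $V_\eps M_\eps Q^2u_lx$ cover $E$, and each lies in a Bowen ball of radius $4\eps$. If one of them meets $E$ and $k$ is large, then
\[
\int_{Qu_l}W_k(ux)\,du\geq c_\eps\exp\Big(k\Big(\int\ph\,d\mu-h-C\eps^{c}\Big)\Big).
\]
Now \eqref{Eq_W} bounds the number of these sets, and $h_\mu(a)+\int\ph\,d\mu\leq h+q(\ph)$ follows.

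For the second inequality, fix $\theta<\kappa$ and $k$. By \eqref{Eq_height}, there is a compact set $K$, independent of $R$, outside which
\begin{equation}\label{Eq_far}
L^k_{\ph+b\zeta_R}\al\leq Ce^{k(\ph_\infty+b-\theta)}\al.
\end{equation}
If $R$ is large, then $S_k\zeta_R=0$ on $B_0K$, so $L^k_{\ph+b\zeta_R}\al\leq C\|L_\ph^k\|\al$ on $K$. The constants $C$ do not depend on $k$ or $R$. Let $R\to\infty$, then $k\to\infty$, and then $\theta\to\kappa$.
\end{proof}

From now until Section \ref{Sec5}, assume $P(\ph)>\ph_\infty+h-\kappa$. After adding a constant to $\ph$, we have
\[
q(\ph)=0>\ph_\infty-\kappa.
\]
Write $L=L_\ph$. By \eqref{Eq_far} with $b=0$, there are an integer $T$ and a compact set $K$ with
\begin{equation}\label{Eq_drift}
L^T\al\leq\tfrac12\al+C\one_K.
\end{equation}
Each step of a path has bounded length. Put $\ell(R)=\lfloor c_0R\rfloor$ with $c_0\in(0,1)$ small. For large $R$, if a path of length $\ell(R)$ starts or ends outside $\Om_R$, then all paths of that length with the same starting point avoid $K$. Therefore
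\begin{equation}\label{Eq_tail}
\|\one_{X\smallsetminus\Om_R}L^{\ell(R)}\|+\|L^{\ell(R)}\one_{X\smallsetminus\Om_R}\|\leq Ce^{-cR},
\end{equation}
where the indicators act by multiplication. Let $D_0$ be the right derivative of $s\mapsto q(s\ph)$ at $s=1$.

\begin{prop}\label{Prop_exist}
We have $P(\ph)=h$, and $\ph$ has an equilibrium state $\mu$ with $h_\mu(a)\leq h-D_0$.
\end{prop}
\begin{proof}
Let $s>1$ be close to $1$, and put $\delta=(s-1)^2$. The potential $s\ph-q(s\ph)$ also satisfies an inequality of the form \eqref{Eq_drift}. Iterating it shows that $\limsup_k\frac1k\log\|L_{s\ph}^k1\|=q(s\ph)$. So there are arbitrarily large $k$, and points $x$, with
\[
Z:=\int_{B_0}e^{sS_k\ph(ux)}\,du\geq e^{k(q(s\ph)-\delta)}\al(x).
\]
Let $p$ be the probability measure on $B_0$ with density $e^{sS_k\ph(ux)}/Z$. Let $\nu_s$ be its image under $u\mapsto ux$, and let $\mu_s=\frac1k\sum_{i=0}^{k-1}a^i_*\nu_s$. Given finitely many bounded H\"older potentials $\psi$, Jensen's inequality and \eqref{Eq_W} show that, for large $k$,
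\begin{equation}\label{Eq_Jensen}
\int\psi\,d\mu_s\leq\frac1k\log\int e^{S_k\psi}\,d\nu_s\leq q(s\ph+\psi)-q(s\ph)+2\delta.
\end{equation}

Fix $0<b<\kappa-\ph_\infty$. Let $s\downarrow1$ along a sequence, with $k\to\infty$ so fast that \eqref{Eq_Jensen} holds for $\psi=(1-s)\ph$ and eventually for each $\psi=b\zeta_R$ with $R$ an integer. The first choice gives $\liminf\int\ph\,d\mu_s\geq D_0$. The others give $\limsup\int\zeta_R\,d\mu_s\leq q(\ph+b\zeta_R)/b$, which tends to $0$ as $R\to\infty$ by Lemma \ref{Lem_upper}. Hence a subsequence of $\mu_s$ converges to an invariant probability measure $\mu$ with $\int\ph\,d\mu\geq D_0$.

Take a finite partition $\cP$ with $\mu$-null boundaries and one atom $P_\infty$ disjoint from $\Om_R$. Let the other atoms lie in $\Om_{R+1}$ and have diameter less than $\eps$, where $\eps$ is much smaller than the injectivity radius there. Write $\cP^{(k)}=\bigvee_{i=0}^{k-1}a^{-i}\cP$, and consider an atom of $\cP^{(k)}$ with $t$ visits to $P_\infty$. We claim that the set of $u\in B_0$ with $ux$ in this atom has measure at most $C_\eps C^te^{-kh}$, with $C$ independent of $R$ and $\eps$. Indeed, cover this set inductively by right translates of $a^{-i}U_{2\eps}a^i$. In passing from $i$ to $i+1$, each translate is replaced by one translate if the next atom is small, and by at most $C$ translates if it is $P_\infty$.

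By the claim and Jensen's inequality on each atom,
\[
\log Z-sk\int\ph\,d\mu_s=-\int\log\frac{dp}{du}\,dp\leq H_{\nu_s}(\cP^{(k)})-kh+Ck\mu_s(P_\infty)+C_\eps.
\]
Misiurewicz's subadditivity argument, also used in \cite[Section 3]{Kim24}, gives
\[
\frac1NH_{\mu_s}(\cP^{(N)})\geq\frac1kH_{\nu_s}(\cP^{(k)})-\frac{2N\log|\cP|}{k}
\]
for each $N$. Letting $s\to1$ and then $N\to\infty$, we get $h_\mu(a)\geq h-\int\ph\,d\mu-C\mu(P_\infty)$. Now let $R\to\infty$ and compare with Lemma \ref{Lem_upper}.
\end{proof}

\section{Regularity estimates using a Radon transform}\label{Sec3}
In this section and the next, assume also that all equilibrium states have entropy greater than $h-\Theta$. Then $D_0<\Theta$ by Proposition \ref{Prop_exist}. Fix $D\in(D_0,\Theta)$ and a bounded H\"older potential $\psi$. For complex $z$ with $|z|\leq1$, put $\ph_z=\ph+z\psi$ and $L_z=L_{\ph_z}$. Below, $J_k$ refers to $\ph_z$ and $W_k$ to $\ph$. Let $\ga\in(0,1]$ be any exponent for which $\ph$, $\psi$ and the $J_k$ are uniformly H\"older. Define
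\[
\osc_tf=\sup_{g\in G_t}\|f(g\,\cdot)-f\|,\qquad\|f\|_\ga=\|f\|+\sup_{0<t\leq1}t^{-\ga}\osc_tf,
\]
and define $\osc^M_t$ with $M_t$ in place of $G_t$. Multiplying $t\leq1$ by a constant changes these oscillations by a bounded factor. Our aim is the following inequality.

\begin{prop}\label{Prop_reg}
There are $\ga',\eta',z_0,C>0$ such that for $|z|\leq z_0$ and $k\geq0$,
\[
\|L_z^kf\|_{\ga'}\leq Ce^{-\eta'k}\|f\|_\ga+C\max_{0\leq i\leq k}e^{-\eta'i}\|L_z^{k-i}f\|.
\]
\end{prop}

We work with a small constant $\eps>0$, a large integer $j$, and the scales
\[
\tau=e^{-\chi j},\qquad\sigma=\tau e^{2\eps j},\qquad\rho=e^{-\eps j},\qquad R=\eps j.
\]
We write $E\lesssim F$ if $E\leq C_\delta e^{(\delta+C|z|)j}F$ for every $\delta>0$, with $C$ independent of $\delta$. Since $q(\ph)=0$, for $k=O(j)$ we have $\|L_z^k\|\lesssim1$ and $\int_BW_k(ux)\,du\lesssim\al(x)$.

\begin{lem}\label{Lem_shift}
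Let $k=O(j)$, $t\leq C\rho$ and $w\in M_t$. Then
\begin{gather}
\|(L_z^kf)(w\,\cdot)-L_z^k(f(w\,\cdot))\|\lesssim t^\ga\|f\|,\label{Eq_commute}\\
\osc_t(L_z^kf)\lesssim t^\ga\|f\|+\osc_t^Mf+\osc_{te^{-\chi k}}f.\label{Eq_shift}
\end{gather}
\end{lem}
\begin{proof}
For $g\in G_t$ and bounded $u$, write $ug=vw'u'$ with $v\in V_{Ct}$, $w'\in M_{Ct}$ and $u'\in U$. The map $u\mapsto u'$ is $O(t)$-close to the identity in $C^1$. Change variables accordingly in formula \eqref{Eq_power} for $L_z^kf(gx)$, and compare with $L_z^kf(x)$. The factor $J_k$ changes by $O(t^\ga)$ and the Birkhoff sum by $O(kt^\ga)$. The function $f$ is evaluated at $(a^kva^{-k})w'a^ku'x$. This gives \eqref{Eq_shift}. If $g=w$, then $v$ is trivial and $w'=w$, which gives \eqref{Eq_commute}.
\end{proof}

For a smooth function $\beta$ supported in $V_1\times U_1$, define
\[
\cA F(x)=\bE_{w\in M_\sigma}F(wx),\qquad\cR_\beta F(x)=\iint\beta(v,u)F(vux)\,dv\,du.
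\]

\begin{lem}\label{Lem_Radon}
There are $C$ and $p$, independent of $\sigma$ and $\beta$, such that $(I-\cA)^r\cR_\beta$ has norm at most $C\|\beta\|_{C^p}\sigma^{r/2}$ on $L^2(m_X)$.
\end{lem}
\begin{proof}
We use H\"ormander's theorem \cite[Section 4.3]{Hor71}. Let $\mathcal C$ be a homogeneous canonical relation between the cotangent bundles, with zero sections removed, of two $N$-dimensional manifolds. Suppose that its projections to the manifolds are submersions, and that its projections to the cotangent bundles have rank at least $N+k$. Then the associated Fourier integral operators of order at most $(k-N)/2$ map $L^2_{\mathrm{comp}}$ continuously to $L^2_{\mathrm{loc}}$.

First let $\cR_\beta$ act on functions on $G$. Its kernel is a smooth density on $\{(g,vug)\}$, so it is a Fourier integral operator of order $-\dim\fu$. Identify covectors with elements of $\fg$ by right translation and the Killing form. The canonical relation is then
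\[
\big\{\big(g,\Ad(u^{-1})\xi;\ vug,\Ad(v)\xi\big):g\in G,\ v\in V,\ u\in U,\ 0\neq\xi\in\fm\big\}.
\]
The map $(u,\xi)\mapsto\Ad(u^{-1})\xi$ has rank $\dim\fm+\rank(\ad\xi|_\fu)$. By duality, so does $(v,\xi)\mapsto\Ad(v)\xi$. The theorem therefore applies with $k=\dim\fm+r$, and it allows the order $r/2-\dim\fu$. Hence $\cR_\beta$ maps $L^2_{\mathrm{loc}}$ to the Sobolev space $H^{r/2}_{\mathrm{loc}}$. By the closed graph theorem, each local norm is $O(\|\beta\|_{C^p})$ for some $p$.

Locally, $(I-\cA)^r$ has norm $O(1)$ on $L^2$, and norm $O(\sigma^r)$ from $H^r$ to $L^2$. By interpolation, its norm from $H^{r/2}$ to $L^2$ is $O(\sigma^{r/2})$. Thus, for some bounded $O\subset G$,
\[
\|(I-\cA)^r\cR_\beta F\|_{L^2(G_1)}\leq C\|\beta\|_{C^p}\sigma^{r/2}\|F\|_{L^2(O)}.
\]
For $F\in L^2(m_X)$, apply this to $g\mapsto F(gy)$, square, and integrate over $y\in X$.
\end{proof}

The next lemma is the central estimate. It gives a gain in the norm
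\[
\|f\|_*=\sup_x\al(x)^{-1}\big(\bE_{w\in M_\rho}|f(wx)|^2\big)^{1/2},
\]
up to an error which is small in the norm $\|\cdot\|$. Put $\cT=(I-\cA)^rL_z^{4j}$ and $\eta_0=(\Theta-D)/2$.

\begin{lem}\label{Lem_block}
If $\eps$ is small enough, there is $\eta\in(0,\ga\eps]$ with the following property. Whenever $\|f\|<\infty$, we can write $\cT f=f'+f''$ with
\[
\|f'\|_*\lesssim e^{-\eta_0j}\|f\|_*\quad\text{and}\quad\|f''\|\lesssim\cE(f):=e^{-\eta j}\|f\|+\osc_\tau f.
\]
\end{lem}
\begin{proof}
It suffices to find, uniformly in $x$, a function $b_x$ on $M_\rho$ such that
\begin{gather}
|\cT f(wx)-b_x(w)|\leq e_0\,\al(wx)\quad\text{with }e_0\lesssim\cE(f),\label{Eq_goal1}\\
\bE_{w\in M_\rho}|b_x(w)|^2\lesssim e^{-2\eta_0j}\|f\|_*^2\,\al(x)^2.\label{Eq_goal2}
\end{gather}
Indeed, let $f''$ be $\cT f$ with its modulus truncated at $e_0\al$. Then $|f'(wx)|\leq|b_x(w)|$. So we fix $x$.

\textit{Step 1: atypical orbits.} Call $y\in X$ \textit{good} if $y,a^jy\in\Om_R$ and $S_j\ph(y)\leq Dj$. Fix a bounded set $B\subset U$ and a constant $C_0$. Let $B'$ consist of those $u\in B$ for which either
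\begin{itemize}
\item $a^iux\notin\Om_{R-C_0}$ for some $i\in\{j,2j,3j\}$, or
\item $S_j\ph(a^iux)>Dj-C_0$ for some $i\in\{j,2j\}$.
\end{itemize}
Then, for some $\eta\in(0,\ga\eps]$,
\begin{equation}\label{Eq_bad}
\int_{B'}W_{4j}(ux)\,du\lesssim e^{-\eta j}\al(x).
\end{equation}
To see this, pass to paths by \eqref{Eq_compare}. The first condition contributes at most $C\|L^i\one_{X\smallsetminus\Om_{R-C}}L^{4j-i}\|\al(x)$, and \eqref{Eq_tail} applies. The second contributes at most
\[
Ce^{-sDj}\|L^iL^j_{(1+s)\ph}L^{3j-i}\|\al(x)
\]
for any fixed $s>0$. Since $D>D_0$, we can choose $s$ with $q((1+s)\ph)<sD$.

\textit{Step 2: inserting the Radon transform.} We cut orbits at time $2j$. Put
\[
\Phi(y)=e^{S_{2j}\ph_z(y)}f(a^{2j}y),
\]
and let $\nu$ be the image of $J_{4j}(x,u)e^{S_{2j}\ph_z(ux)}\,du$ under $u\mapsto a^{2j}ux$. Thus $L_z^{4j}f(x)=\int\Phi\,d\nu$. Let $\Phi_0$ equal $\Phi$ at good points and $0$ elsewhere. Let $\nu_0$ be the restriction of $\nu$ to the points $y$ for which $a^{-j}y$ is good. We claim that
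\begin{equation}\label{Eq_insert}
\Big|L_z^{4j}f(wx)-\int\Phi_0(gv'u'wg'y)\,d\nu_0(y)\Big|\lesssim\cE(f)\al(x)
\end{equation}
for all $w\in M_{2\rho}$, $g,g'\in G_\tau$, $v'\in V_\rho$ and $u'\in U_\rho$.

The $M$-component of $v'u'w$ is $w$. So $gv'u'wg'=v_1w_1u_1$ with $v_1\in V_{C\rho}$, $w_1\in M_{C\tau}w$ and $u_1\in U_{C\rho}$. Since $a^{2j}v_1a^{-2j}\in V_\tau$,
\[
|\Phi(v_1w_1u_1y)-\Phi(wu_1y)|\lesssim(\rho^\ga\|f\|+\osc_\tau f)\,W_{2j}(u_1y).
\]
In an integral against $\nu$, the factor $u_1$ is absorbed by the substitution $u\mapsto(a^{-2j}u_1a^{2j})u$. This changes $J_{4j}$ and $S_{2j}\ph_z$ by $O(\rho^\ga)$. Next, $\int\Phi(wy)\,d\nu$ differs from $L_z^{4j}(f(w\,\cdot))(x)$ only by a change of $O(j\rho^\ga)$ in the exponent, and \eqref{Eq_commute} applies. This proves \eqref{Eq_insert} with $\Phi,\nu$ in place of $\Phi_0,\nu_0$. After the same substitution, the part removed in passing to $\Phi_0,\nu_0$ lies in a set $B'$ as in Step 1. So the claim follows from \eqref{Eq_bad}.

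Choose a smooth probability density $\beta$ supported in $V_\rho\times U_\rho$ with $\|\beta\|_{C^p}\leq\rho^{-C}$. Put $\Phi_1=\bE_{g\in G_\tau}\Phi_0(g\,\cdot)$, and let $\nu_1$ be the density of $\bE_{g'\in G_\tau}g'_*\nu_0$ with respect to $m_X$. Average \eqref{Eq_insert} over $g,g',v',u'$, and apply $(I-\cA)^r$ in the variable $w$. We obtain \eqref{Eq_goal1} with
\[
b_x(w)=\int F(wy)\nu_1(y)\,dm_X(y),\qquad F=(I-\cA)^r\cR_\beta\Phi_1.
\]
By the Cauchy--Schwarz inequality and the invariance of $m_X$,
\begin{equation}\label{Eq_CS}
\int_{M_\rho}|b_x|^2\,dw\leq\|\nu_1\|_{L^1}\cdot\sup_y\int_{M_\rho}|\nu_1(wy)|\,dw\cdot\|F\|_{L^2}^2.
\end{equation}
The first factor is $\lesssim\al(x)$ by \eqref{Eq_W}. In the rest of the proof, the constants $C$ in exponents do not depend on $\eps$.

\textit{Step 3: the first half of the orbit.} We show that
\begin{equation}\label{Eq_past}
\int_{M_\rho}|\nu_1(wy)|\,dw\lesssim e^{Dj+CR}\al(x).
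\end{equation}
We may assume $y\in\Om_{R+1}$. For small $\eps$, the injectivity radius there is much larger than $\tau$. So the left side is at most $C\tau^{-\dim G}\int\Psi\,d|\nu_0|$, where
\[
\Psi(y')=\int_{M_\rho}\one_{G_{2\tau}y}(wy')\,dw.
\]
In the definition of $\nu_0$, bound the Birkhoff sum of $\ph$ from time $j$ to time $2j$ by $Dj$. Then average over left translations of $u$ by $a^{-j}U_1a^j$, and use \eqref{Eq_W} for the first $j$ steps. This gives
\[
\int\Psi\,d|\nu_0|\lesssim e^{Dj}\al(x)\sup_{y'\in\Om_{R+1}}\int_{U_1}\Psi(a^juy')\,du.
\]
Since $a^jV_1a^{-j}\subset V_\tau$, the last integral is at most a constant times the Haar measure of
\[
\{g\in V_1M_1U_1:a^jgy'\in G_{C\tau}y\}.
\]
The map $g\mapsto gy'$ is at most $Ce^{CR}$-to-one on $V_1M_1U_1$, and $a$ preserves $m_X$. So this measure is at most $Ce^{CR}\tau^{\dim G}$, which proves \eqref{Eq_past}.

\textit{Step 4: the second half of the orbit.} We show that
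\begin{equation}\label{Eq_future}
\|\Phi_1\|_{L^2}^2\lesssim e^{Dj+CR}\|f\|_*^2.
\end{equation}
Put $Q=a^{-j}U_1a^j$ and $Q'=a^{-j}U_2a^j$. As $Q\subset U_\tau$, we have $|\Phi_1(y)|\leq C\,\bE_{g\in G_{C\tau}}\bE_{u\in Q}|\Phi_0(ugy)|$. Also $Qw\subset wQ'$ for $w\in M_\rho$. By the invariance of $m_X$,
\[
\|\Phi_1\|_{L^2}^2\leq C\int\bE_{w\in M_\rho}\big(\bE_{u\in Q'}|\Phi_0(wuy)|\big)^2\,dm_X(y).
\]
Let $W'(y)=W_{2j}(y)$ if $y,a^jy\in\Om_{R+1}$ and $S_j\ph(y)\leq Dj+1$, and let $W'(y)=0$ otherwise. Since $j\rho^\ga$ is small,
\[
\big(\bE_{w\in M_\rho}|\Phi_0(wy)|^2\big)^{1/2}\lesssim\|f\|_*W'(y).
\]
Minkowski's inequality now gives
\[
\|\Phi_1\|_{L^2}^2\lesssim\|f\|_*^2\cdot\sup_y\bE_{u\in Q'}W'(uy)\cdot\|W'\|_{L^1}.
\]
By \eqref{Eq_W} and the bound for $\al$ on $\Om_{R+3}$,
\begin{align*}
\bE_{u\in Q'}W'(uy)&\leq Ce^{Dj}\sup_{y'\in\Om_{R+3}}\int_{U_2}W_j(uy')\,du\lesssim e^{Dj+CR},\\
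\|W'\|_{L^1}&\leq C\int_{\Om_{R+2}}\int_{U_1}W_{2j}(uy)\,du\,dm_X(y)\lesssim e^{CR}.
\end{align*}
This proves \eqref{Eq_future}.

Finally, combine \eqref{Eq_CS}, \eqref{Eq_past}, \eqref{Eq_future} and Lemma \ref{Lem_Radon}. As $\sigma^r=e^{-2\Theta j+2r\eps j}$,
\[
\bE_{w\in M_\rho}|b_x(w)|^2\lesssim e^{(2D-2\Theta+C\eps)j}\|f\|_*^2\,\al(x)^2.
\]
This is \eqref{Eq_goal2} once $C\eps\leq\Theta-D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop_reg}]
Fix $\eps<\min(1,\chi/4)$ and $\eta$ as in Lemma \ref{Lem_block}. By \eqref{Eq_shift}, we have $\cE(\cT f)\lesssim\cE(f)$. Since $\cE(f'')\leq C\|f''\|$, also $\cE(f')\lesssim\cE(f)$. Fix an integer $N$ with $N\eta_0\geq\eta+\frac12\chi\dim M$. Applying the lemma $N$ times, we get $\cT^Nf=F'+F''$ with
\[
\|F'\|_*\lesssim e^{-N\eta_0j}\|f\|,\qquad\cE(F')+\|F''\|\lesssim\cE(f).
\]
Comparing $F'$ with its average over $M_\tau$ shows that
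\[
\|F'\|\leq\osc_\tau F'+C\tau^{-\frac12\dim M}\|F'\|_*.
\]
Thus $\|\cT^Nf\|\lesssim\cE(f)$. By \eqref{Eq_commute}, the function $F=L_z^{4Nj}f$ satisfies $\|(I-\cA)^{rN}F\|\lesssim\cE(f)$.

Put $t=\tau e^{\eps j}$. We have $F-(I-\cA)^{rN}F=\cA F_1$ with $\|F_1\|\lesssim\|f\|$, and $\osc_t^M(\cA F_1)\leq C(t/\sigma)\|F_1\|$. Hence $\osc^M_tF\lesssim\cE(f)$. Also $\osc_\tau F\lesssim\cE(f)$ by \eqref{Eq_shift}. Apply \eqref{Eq_shift} once more, to $F$ and with $k=j$. With $N_0=4N+1$, we obtain
\begin{equation}\label{Eq_scale}
\osc_{e^{-(\chi-\eps)j}}(L_z^{N_0j}f)\lesssim e^{-\eta j}\|f\|+\osc_{e^{-\chi j}}f.
\end{equation}
For $0\leq i<N_0j$, inequality \eqref{Eq_shift} alone gives
\begin{equation}\label{Eq_last}
\osc_{e^{-(\chi-\eps)j}}(L_z^if)\lesssim e^{-\eta j}\|f\|_\ga.
\end{equation}

Let $j_0=j$, $j_{l+1}=\lfloor\chi j_l/(\chi-\eps)\rfloor$ and $k_l=N_0(j_0+\dots+j_l)$. For large $j$ the $j_l$ grow geometrically, so $k_l\leq C_1j_l$ with $C_1$ independent of $j$ and $l$. For $j$ large and $|z|\leq z_0$ small, the implicit factors in \eqref{Eq_scale} and \eqref{Eq_last} are at most $e^{\eta j/(2C_1)}$. Given $k$, let $l_*$ be the first index with $k_{l_*}>k$. Apply \eqref{Eq_scale} with $j_0,\dots,j_{l_*-1}$, and then \eqref{Eq_last} with $j_{l_*}$. This gives
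\[
\osc_{e^{-(\chi-\eps)j}}(L_z^kf)\leq\sum_{l<l_*}e^{-\eta j_l/2}\|L_z^{k-k_l}f\|+e^{-\eta j_{l_*}/2}\|f\|_\ga.
\]
With $\eta'=\eta/(4C_1)$ we have $e^{-\eta j_l/2}\leq e^{-\eta j_l/4}e^{-\eta'k_l}$. The proposition follows with $\ga'=\eta/(4\chi)$.
\end{proof}

\section{Construction of a mixing measure}\label{Sec4}
The element $a$ is mixing for $m_X$ by the Howe--Moore theorem. Margulis's thickening argument (see \cite[Section 2]{KM96}) then gives the following fact.
\begin{itemize}
\item[($*$)] If $K'\subset X$ is compact and $O\subset X$ is open and non-empty, then $a^kU_{1/2}x$ meets $O$ for all $x\in K'$ and all large $k$.
\end{itemize}

\begin{prop}\label{Prop_RPF}
There are a function $H>0$ with $\|H\|_{\ga'}<\infty$ and $LH=H$, and a fully supported measure $\lambda$ with $\lambda(\al)<\infty$, $\lambda(H)=1$ and $\lambda L=\lambda$. For every $\ga\in(0,1]$ there are $C,c>0$ such that
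\[
\|L^kf-\lambda(f)H\|\leq Ce^{-ck}\|f\|_\ga.
\]
\end{prop}
\begin{proof}
\textit{The eigenfunction.} For $0<s<1$, put
\[
Z(s)=\sum_{k\geq0}s^k\|L^k\al\|,\qquad H_s=\frac1{Z(s)}\sum_{k\geq0}s^kL^k\al.
\]
Since $q(\ph)=0$, the sums converge and $\|L^k\al\|\geq1$. So $Z(s)\to\infty$ as $s\to1$. Proposition \ref{Prop_reg} gives $\sum_ks^k\|L^k\al\|_{\ga'}\leq CZ(s)$, hence $\|H_s\|_{\ga'}\leq C$. Let $H$ be a locally uniform limit of $H_s$ along a sequence $s\to1$. From $sLH_s=H_s-\al/Z(s)$ we get $LH=H$.

Let $Y$ be a finite $\delta$-dense subset of $\Om_R$. By \eqref{Eq_tail}, for $k\geq\ell(R)$,
\[
\|L^k\al\|\leq Ce^{-cR}\|L^{k-\ell(R)}\al\|+C\delta^{\ga'}\|L^k\al\|_{\ga'}+\sum_{y\in Y}L^k\al(y).
\]
Take $R$ large and $\delta$ small, multiply by $s^k/Z(s)$, and sum over $k$. We find $\sum_{y\in Y}H(y)\geq1/2$. By ($*$) and \eqref{Eq_power}, $H=L^kH$ is then positive everywhere. Now \eqref{Eq_drift} gives
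\begin{equation}\label{Eq_driftH}
L^T\al\leq\tfrac12\al+CH,
\end{equation}
so $\sup_k\|L^k\|<\infty$.

\textit{Convergence.} The operator $\Pi F=L(HF)/H$ defines a Feller Markov chain on $X$. The function $\Lambda=\al/H$ is proper by \eqref{Eq_tail}, and $\Pi^T\Lambda\leq\frac12\Lambda+C$. Hence there is a stationary probability measure $\pi$ with $\pi(\Lambda)<\infty$. It has full support by ($*$). Put $\lambda=H^{-1}\pi$.

Run two independent copies of the chain. By the inequality for $\Lambda$, the pair almost surely returns infinitely often to a fixed compact set. By ($*$), it therefore almost surely enters $O\times O$, for any non-empty open set $O$. Let $f\in C_c^\infty(X)$ and $F=f/H$. The functions $\Pi^kF$ are uniformly bounded, and they are locally equicontinuous by Proposition \ref{Prop_reg}. Stopping the pair when it enters $O\times O$, with $O$ small, shows that $\Pi^kF(x)-\Pi^kF(y)\to0$ for all $x,y$. Integrating in $y$ against $\pi$, we get $L^kf\to\lambda(f)H$ pointwise. By equicontinuity and \eqref{Eq_tail}, the convergence holds in the norm $\|\cdot\|$.

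The convergence extends uniformly to $\{\|f\|_\ga\leq1\}$, for every $\ga$. Indeed, the functions $(1-\zeta_R)f$ form a totally bounded subset of the closure of $C_c^\infty(X)$. For the remaining parts, \eqref{Eq_tail} gives $\|L^k(\zeta_Rf)\|+|\lambda(\zeta_Rf)|\leq Ce^{-cR}$ when $k\geq\ell(R)$.

\textit{The rate.} We may assume that $\ga$ is small and $\lambda(f)=0$. Combine Proposition \ref{Prop_reg} with uniform convergence for the exponent $\ga'$. For some $N$ and all $k$,
\[
\|L^{k+N}f\|\leq\tfrac14e^{-\eta'k}\|f\|_\ga+\tfrac14\max_{0\leq i\leq k}e^{-\eta'i}\|L^{k-i}f\|.
\]
The exponential bound follows by induction, for any $c\in(0,\eta']$ with $e^{cN}\leq2$.
\end{proof}

\begin{prop}\label{Prop_analytic}
Put $Z_k(z)=\lambda(L_z^kH)$. On a disc about $0$, the functions $\frac1k\log Z_k$ are holomorphic and converge uniformly. For real $z$ the limit is $q(\ph_z)$.
\end{prop}
\begin{proof}
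Write $f_k=L_z^kH$ and $b=2\|H\|+2$. We claim that $\|f_k\|\leq b|Z_k|$ for all $k$ if $z$ is small. As $\|L_z-L\|\leq C|z|$ and $\lambda L=\lambda$, the claim for $k$ implies
\begin{equation}\label{Eq_ratio}
|Z_{k+1}-Z_k|\leq C|z||Z_k|.
\end{equation}
Let $N$ be a large integer. For small $z$, the claim holds for $k<N$ by continuity. Suppose it holds for all indices below $k+N$. By \eqref{Eq_ratio}, $|Z_{k-i}|\leq e^{\eta'i}|Z_k|$ for $i\leq k$. Since $Z_0=1$, Proposition \ref{Prop_reg}, applied with $\ga$ small enough, gives $\|f_k\|_{\ga'}\leq C|Z_k|$. Here $C$ is independent of $k$ and $N$. By Proposition \ref{Prop_RPF}, $N$ can be chosen in advance so that $\|L^Nf_k-Z_kH\|\leq|Z_k|/2$. For small $z$, we conclude that
\[
\|f_{k+N}\|\leq(\|H\|+1)|Z_k|\leq b|Z_{k+N}|,
\]
which proves the claim.

By \eqref{Eq_ratio}, the holomorphic functions $Z_k$ have no zeros in a fixed disc, and the functions $\frac1k\log Z_k$ are uniformly bounded there. For small real $z$, \eqref{Eq_driftH} gives $L_z^T\al\leq\frac23\al+CH$, while $Z_{k+T}\geq\frac34Z_k$. Together with the claim, this yields $cZ_k\leq\|L_z^k\al\|\leq CZ_k$. So $\frac1k\log Z_k(z)\to q(\ph_z)$ for such $z$, and Vitali's theorem finishes the proof.
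\end{proof}

\begin{prop}\label{Prop_measure}
There is a fully supported, exponentially mixing, $a$-invariant probability measure $\mu_\ph$ such that, for every bounded H\"older potential $\psi$,
\[
\frac{d}{ds}\Big|_{s=0}q(\ph+s\psi)=\int\psi\,d\mu_\ph.
\]
\end{prop}
\begin{proof}
Consider the stationary chain together with its increments. Thus $x_0$ has law $\pi$, and $x_i=au_ix_{i-1}$. Given the past and $x_{i-1}=x$, the increment $u_i$ has density
\[
\omega(u)e^{\ph(ux)+\Delta(x,u)}H(aux)/H(x).
\]
The points $a^{-i}x_i=u^{(i)}x_0$ converge to a point $y$, and
\begin{equation}\label{Eq_shadow}
d(a^ky,a^{-i}x_{k+i})\leq Ce^{-\chi i}\qquad(i,k\geq0).
\end{equation}
Shifting the chain replaces $y$ by $ay$, so the law $\mu_\ph$ of $y$ is invariant. Each $x_i$ has the fully supported law $\pi$, so $\mu_\ph$ has full support by \eqref{Eq_shadow}.

Let $F_1,F_2$ be bounded H\"older functions. By \eqref{Eq_shadow}, the covariance of $F_1(y)$ and $F_2(a^ky)$ is within $Ce^{-ci}$ of the covariance of $F_1(a^{-i}x_i)$ and $F_2(a^{-i}x_{k+i})$. The latter is $O(e^{Ci-ck})$ by Proposition \ref{Prop_RPF}, applied to $H\cdot(F_2\circ a^{-i})$. Both bounds are proportional to the product of the H\"older norms. Taking $i$ to be a small multiple of $k$ gives exponential mixing.

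Finally, by \eqref{Eq_power} and \eqref{Eq_shadow}, $Z_k(z)$ is the expectation of $e^{z\Sigma_k}$, for a random variable $\Sigma_k=S_k\psi(y)+O(1)$ which does not depend on $z$. So $Z_k'(0)=k\int\psi\,d\mu_\ph+O(1)$, and Proposition \ref{Prop_analytic} gives the formula for the derivative.
\end{proof}

\section{Proofs of Theorem \ref{Thm_main} and Corollary \ref{Cor_main}}\label{Sec5}
\begin{proof}[Proof of Theorem \ref{Thm_main}]
Proposition \ref{Prop_exist} gives an equilibrium state. Without the normalization, it says that $P=h+q$ for all potentials satisfying the pressure condition. This condition is open for the supremum norm, so $P(\ph+s\psi)=h+q(\ph+s\psi)$ for small $s$. Under the entropy hypothesis, (3) now follows from Proposition \ref{Prop_analytic}.

If $\mu$ is any equilibrium state, then $P(\ph+s\psi)\geq P(\ph)+s\int\psi\,d\mu$ for all $s$. Hence $\int\psi\,d\mu$ is the derivative of the pressure at $0$, which equals $\int\psi\,d\mu_\ph$ by Proposition \ref{Prop_measure}. As $\psi$ is arbitrary, $\mu=\mu_\ph$. This proves (1) and (2).
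\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_main}]
(1) Here $h=m+n$ and $\chi=\frac1m+\frac1n$, and we may take $\kappa=1$ by Lemma \ref{Lem_height}. A nonzero element of $\fm$ is a block diagonal matrix $(A,B)$ of trace zero. It acts on $\fu=M_{m,n}(\bR)$ by $Y\mapsto AY-YB$. If $A$ is not scalar, choose a column vector $v$ with $v$ and $Av$ independent. The map is injective on the matrices whose columns are multiples of $v$, so its rank is at least $n$. In the same way, the rank is at least $m$ if $B$ is not scalar. If both blocks are scalar, the rank is $mn$. The values $n$ and $m$ occur when one block is zero and the other has rank one, after subtracting a scalar matrix. Thus $r=\min(m,n)$ and $\Theta=\frac{m+n}{2\max(m,n)}\leq1$.

If $\sup\ph-\inf\ph<\Theta$, the Haar measure shows that $P(\ph)>\sup\ph+h-\Theta$. This implies both hypotheses of Theorem \ref{Thm_main}.

(2) Let $\delta_0=1$, and choose $\delta_l>0$ with $\sum_{l\geq1}\delta_l\leq\eps/2$. We construct compactly supported potentials $\psi_l$ with $q(\psi_l)\leq-1+\delta_l$. By \eqref{Eq_height}, we can start with $\psi_0=0$. Given $\psi_l$, Lemma \ref{Lem_upper} shows that
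\[
\limsup_{R\to\infty}q(\psi_l-\delta_l+\delta_l\zeta_R)\leq\max\{q(\psi_l)-\delta_l,-1\}=-1.
\]
So we may take $\psi_{l+1}=\psi_l-\delta_l(1-\zeta_R)$ with $R$ large.

The decreasing limit $\psi$ of the $\psi_l$ is Lipschitz and tends to $0$ at infinity. By Lemma \ref{Lem_upper}, $P(\psi)\leq m+n-1$. Put
\[
\ph=\psi-\tfrac\eps2e^{-d(\cdot,x_*)},
\]
so that $-1-\eps\leq\ph<0$. Since $\ph<\psi$ everywhere, each invariant probability measure satisfies $h_\mu(a)+\int\ph\,d\mu<m+n-1$. On the other hand, $\ph$ tends to $0$ at infinity, so the escaping measures of Theorem \ref{Thm_cusp} give $P(\ph)\geq m+n-1$. Hence $P(\ph)=m+n-1$, and the supremum is not attained.
\end{proof}

\end{document}
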